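\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{A Kenig--Toro theorem for higher order elliptic systems\\ in Reifenberg flat domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ solve a symmetric Legendre--Hadamard system of order $2m$, with zero Dirichlet data, in a Reifenberg flat domain with Ahlfors regular boundary. Near any point at which $u$ does not vanish too fast, we prove that $\nabla^mu$ has nonzero nontangential limits almost everywhere. We then show that the mean oscillations of the unit normal and of the logarithm of the boundary energy density are comparable at small scales.

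In particular, one of these functions is in VMO if and only if the other is. This extends the theorem of Kenig and Toro on the Poisson kernel to operators with no maximum principle, such as the Lam\'e system and the powers of the Laplacian.
\end{abstract}

\section{Introduction}

A central question in potential theory and in the theory of free boundaries is how much of the geometry of a rough boundary can be read from one solution of an elliptic equation. For the Laplacian, C.\,Kenig and T.\,Toro \cite{KT1,KT2,KT3} gave an answer below the threshold of continuity: in a sufficiently flat domain with Ahlfors regular boundary, the unit normal has vanishing mean oscillation if and only if the logarithm of the Poisson kernel does. Their proofs rest on the positivity of harmonic measure. Here we prove the corresponding theorem for all homogeneous, symmetric, strongly elliptic systems with constant coefficients, in every order and dimension. We begin with the notation needed to state it.

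Let $n\ge2$ and $m,l\ge1$. For an $\R^l$-valued function $u$, the tensor $\nabla^mu$ takes values in $\R^l\otimes{\rm Sym}^m(\R^n)$. Let $A$ be a real symmetric linear map of this space such that, for some $\kappa>0$,
\begin{equation}\label{LH}
|A|\le\kappa^{-1},\qquad \langle A(a\otimes\xi^m),a\otimes\xi^m\rangle\ge\kappa|a|^2|\xi|^{2m},\qquad a\in\R^l,\ \xi\in\R^n .
\end{equation}
Here $\xi^m$ is the tensor power. The form $\cA(u,\psi):=\int\langle A\nabla^mu,\nabla^m\psi\rangle\,dX$ defines an operator $L$ of order $2m$. Given an open set $\Omega$ and a ball $B$, we call $u\in H^m(B)$ a {\it null solution} in $B$ if $Lu=0$ in $\Omega\cap B$ and $\eta u\in H^m_0(\Omega)$ for all $\eta\in C_0^\infty(B)$. In particular, $u=0$ outside $\Omega$.

For $x\in\pa\Omega$ set $\Omega(x,r):=\Omega\cap B(x,r)$ and $\Delta(x,r):=\pa\Omega\cap B(x,r)$. Let $\sigma$ be the $(n-1)$-dimensional Hausdorff measure on $\pa\Omega$. We call $\Omega$ {\it $\delta$-flat} in $B(x_0,R)$, where $x_0\in\pa\Omega$, if for all $x\in\Delta(x_0,R)$ and $r\le R$ there is a unit vector $e$ such that
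\begin{equation}\label{flat}
\{X\in B(x,r):(X-x)\cdot e>\delta r\}\subset\Omega(x,r)\subset\{X:(X-x)\cdot e>-\delta r\}.
\end{equation}
We call it {\it $(\delta,K)$-flat} if, for the same $x$ and $r$, also
\begin{equation}\label{AR}
\sigma(\Delta(x,r))\le Kr^{n-1}.
\end{equation}
For small $\delta$, the lower bound $\sigma(\Delta(x,r))\ge c(n)r^{n-1}$ follows from (\ref{flat}) by projection. Under (\ref{flat})--(\ref{AR}) the outer unit normal $\nu$ exists $\sigma$-a.e., and the Gauss--Green formula holds.

For a function $f$ on $\pa\Omega$ put
\[
[f]_{x,r}:=\sup_{B(y,s)\subset B(x,r),\ y\in\pa\Omega}\ \fint_{\Delta(y,s)}\Bigl|f-\fint_{\Delta(y,s)}f\,d\sigma\Bigr|\,d\sigma,
\qquad \{f\}_x:=\lim_{r\to0}[f]_{x,r}.
\]
Thus $f$ is locally in VMO on an open subset of $\pa\Omega$ exactly when $\{f\}_x=0$ throughout that subset. Finally, let
\[
M(x,r):=\Bigl(\fint_{\Omega(x,r)}|\nabla^mu|^2dX\Bigr)^{1/2}.
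\]
We call $u$ {\it nondegenerate} at $x_0$ if $\limsup_{r\to0}r^{-1/2}M(x_0,r)>0$. This condition replaces positivity.

Our main result is the following. A quantitative version is given in Theorem~\ref{quant}.

\begin{theorem}\label{main}
There is $\delta=\delta(n,m,l,\kappa)>0$ with the following property. Let $\Omega$ be $(\delta,K)$-flat in $B(x_0,R)$, with $K$ arbitrary, and let $u$ be a null solution in this ball which is nondegenerate at $x_0$. Then, at $\sigma$-a.e.\ point near $x_0$, the tensor $\nabla^mu$ has a nonzero nontangential limit of the form $\pa_\nu^mu\otimes\nu^m$. The boundary energy density
\[
W:=\langle A\nabla^mu,\nabla^mu\rangle\big|_{\pa\Omega}
\]
satisfies $\log W\in{\rm BMO}$ near $x_0$, and for all $x\in\pa\Omega$ near $x_0$,
\begin{equation}\label{equiv}
C^{-1}\{\nu\}_x\le\{\log W\}_x\le C\{\nu\}_x,\qquad C=C(n,m,l,\kappa,K).
\end{equation}
In particular, $\nu\in{\rm VMO}$ near $x_0$ if and only if $\log W\in{\rm VMO}$ near $x_0$. Furthermore, for $0<\lambda<1$, the boundary is of class $C^{1,\lambda}$ near $x_0$ if and only if $\log W\in C^{\lambda}$ near $x_0$.
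\end{theorem}

Nondegenerate null solutions always exist (see \S6.2), so this is a characterization of the domain. There is also a global form.

\begin{theorem}\label{global}
With the same $\delta$, let $\Omega$ be $(\delta,K)$-flat in $B(x_0,R)$ for every $R$. Let $u\not\equiv0$ be a null solution in every ball, with $M(x_0,r)=O(r^{1/2})$ as $r\to\infty$. Then $W$ is defined a.e.\ on $\pa\Omega$ and
\[
C^{-1}\|\nu\|_{\rm BMO}\le\|\log W\|_{\rm BMO}\le C\|\nu\|_{\rm BMO}.
\]
If $W$ is constant, then $\Omega$ is a half-space.
\end{theorem}

For the Laplacian, a barrier argument shows that the Green function is nondegenerate, and $W$ is the square of the Poisson kernel. So Theorem~\ref{main} contains the Kenig--Toro equivalence. For the clamped plate, $W=(\Delta u)^2$. For the Lam\'e system with moduli $\mu_L>0$ and $\lambda_L>-2\mu_L$, we have $W=\mu_L|\pa_\nu u|^2+(\lambda_L+\mu_L)(\nu\cdot\pa_\nu u)^2$. None of the three hypotheses of flatness, (\ref{AR}) and nondegeneracy can be omitted; see \S6.2.

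\medskip

Earlier work concerns two questions.

\smallskip
\noindent{\it The direct problem.} Deduce regularity of $\log W$ from that of $\nu$.

\smallskip
\noindent{\it The free boundary problem.} Deduce regularity of $\nu$ from that of $\log W$.
\smallskip

For the Laplacian, the direct problem was solved by D.\,Jerison and C.\,Kenig \cite{JK} in $C^1$ domains, and in \cite{KT1} for normals in VMO. The free boundary problem was solved in H\"older classes by H.\,Alt and L.\,Caffarelli \cite{AC} and by Jerison \cite{Je}, and in VMO in \cite{KT2,KT3}. J.\,Azzam, M.\,Mourgoglou and X.\,Tolsa \cite{AMT} showed that in $\R^3$ flatness may be replaced by a two-sided NTA condition. There are analogues for the $p$-Laplacian, by J.\,Lewis and K.\,Nystr\"om \cite{LeN}, and for the heat equation, by M.\,Engelstein \cite{En}. The direct problem for H\"older coefficients is treated in \cite{BTZ}. All of these results concern scalar second order equations and use comparison principles.

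For systems and higher order equations, the hodograph method of D.\,Kinderlehrer, L.\,Nirenberg and J.\,Spruck \cite{KNS} applies once the boundary and the solution are classical. The condition $W={\rm const}$ is the free boundary condition for the functional $\cA(u,u)+|\{u\ne0\}|$. J.\,Lamboley and M.\,Nahon \cite{LN} proved $\eps$-regularity for its minimizers in the case of the planar bilaplacian. Recently G.\,De Philippis, J.\,Hirsch and M.\,Nahon \cite{DHN} proved that $\nabla^mu$ is bounded for minimizers under (\ref{LH}); they also point out how little is known about these free boundaries. To our knowledge, neither half of the VMO equivalence was known for the Lam\'e system or for $m>1$. Note that our $u$ is not assumed to minimize such a functional, and $\nabla^mu$ may be unbounded.

\medskip

The proof compares both $\nu$ and $\log W$ with a third quantity, the Carleson norm of the relative oscillation of $\nabla^mu$. Related Carleson estimates for scalar Green functions appear in \cite{DLM}. To bound this norm we linearize the Rellich identity. Linearization of the scalar Bernoulli problem is known to lead to a Neumann problem; see \cite{AW,DS} and, for a variational treatment, \cite{ASW}. Our linearization uses only the vanishing of traces, and needs no graph representation of the boundary. It leads to a half-space problem in which the last Dirichlet datum is confined to a fixed real line. A reflection argument shows that this problem is coercive under (\ref{LH}) alone.

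Section~2 treats the half-space problem. Section~3 contains the estimates for null solutions that follow from flatness. The linearization and the Carleson estimate are in Section~4. In Section~5 we construct the boundary values of $\nabla^mu$ and justify the Rellich identity. Section~6 completes the proofs and discusses the hypotheses.

Constants depend only on $n,m,l,\kappa$, unless a subscript indicates otherwise. From \S4.3 on they may also depend on $K$ and on an exponent $\gamma$. The smallness required of $\delta$ and $\eps$ never depends on $K$.

\section{A model problem in the half-space}

Let $B_r^+:=B(0,r)\cap\{x_n>0\}$, and let $\Pi$ be the flat part of $\pa B_1^+$. For $a\in\R^l$, possibly zero, put
\[
\cV_a:=\{v\in H^m(B_1^+):\ \pa_n^kv=0\ \ (k\le m-2)\ \text{ and }\ \pa_n^{m-1}v\in\R a\ \text{ on }\Pi\}.
\]
Let $\cV_a^0$ consist of the functions in $\cV_a$ that vanish near the spherical part of the boundary. In this section the integral defining $\cA$ is taken over $B_1^+$.

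\begin{lemma}\label{coer}
For $v\in\cV_a^0$ we have $\cA(v,v)\ge\kappa\int|\nabla^mv|^2$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $x'=(x_1,\dots,x_{n-1})$. It suffices to consider $w=e^{i\xi\cdot x'}f(x_n)$, where $f\in H^m(0,\infty)$, $f^{(k)}(0)=0$ for $k\le m-2$, and $f^{(m-1)}(0)=ca$ with $c\in\mathbb C$. We must show that
\[
p(x_n):=\langle A\nabla^mw,\overline{\nabla^mw}\rangle-\kappa|\nabla^mw|^2
\]
has nonnegative integral over $(0,\infty)$. After multiplying $f$ by a unimodular constant, we may assume that $c$ is real. Then the extension $f(t):=(-1)^{m-1}\overline{f(-t)}$, $t<0$, belongs to $H^m(\R)$, and $\nabla^mw(x)=-\overline{(\nabla^mw)(-x)}$. Since $A$ is real and symmetric, $p$ is even. By Plancherel's theorem and (\ref{LH}), $\int_\R p\ge0$.
\end{proof}

\begin{lemma}\label{reg}
Let $v\in\cV_a$ satisfy $Lv=0$ in $B_1^+$ and $\cA(v,\varphi\,x_n^{m-1}a)=0$ for all scalar $\varphi\in C_0^\infty(B(0,1))$. Then
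\[
\sup_{B_{3/4}^+}|\nabla^{m+1}v|\le C\|v\|_{H^m(B_1^+)}.
\]
\end{lemma}

\begin{proof}
After mollification in $x'$, a function in $\cV_a^0$ differs from some $\varphi\,x_n^{m-1}a$ by an element of $H_0^m(B_1^+)$. Hence $\cA(v,\cdot)$ vanishes on $\cV_a^0$. The boundary conditions defining $\cV_a$ are preserved by scalar cut-offs and tangential translations. In view of Lemma~\ref{coer}, the method of difference quotients (see \cite[\S9]{Ag}) bounds all tangential derivatives of $v$ in $H^m$ on smaller half-balls. The hyperplane is noncharacteristic, so the system gives the remaining derivatives. Sobolev's theorem completes the proof.
\end{proof}

\section{Null solutions in flat domains}

Condition (\ref{AR}) is not used in this section. We write $d(X):={\rm dist}(X,\pa\Omega)$, and $\hat X$ denotes a nearest boundary point.

\subsection{Geometric preliminaries}

Fix a radial function $\zeta\in C_0^\infty(B(0,1/2))$ with $\zeta\ge0$ and $\zeta=1$ on $B(0,1/4)$. Let $\zeta_{y,s}(X):=\zeta((X-y)/s)$. For $y\in\R^n$ with $d(y)<s/8$, put
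\begin{equation}\label{edef}
N(y,s):=-s^{1-n}\int_\Omega\nabla\zeta_{y,s}\,dX,\qquad e(y,s):=N(y,s)/|N(y,s)|.
\end{equation}
Comparison with a half-space shows that $|N|\sim1$, and that $e(y,s)$ is within $C\delta$ of the vector in (\ref{flat}) for $B(\hat y,s)$. In particular, (\ref{flat}) holds with $e(x,r)$ and $C\delta$. We shall use the test class
\[
\cT(x,r):=\{\varphi\in C_0^\infty(B(x,r)):|\nabla\varphi|\le1/r\}.
\]

The next lemma is a weak form of the weighted Poincar\'e inequality of Boas and Straube \cite{BS}.

\begin{lemma}\label{poin}
If $\Omega$ is $\delta$-flat in $B(x,10r)$ and $\delta$ is small, then for $f\in C^1(\Omega(x,10r))$,
\[
\inf_c\int_{\Omega(x,r)}|f-c|^2\le Cr^{1/4}\int_{\Omega(x,10r)}d^{7/4}|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
If $\delta\le\tau$, a surface ball of radius $s$ is covered by $C\tau^{1-n}$ surface balls of radius $\tau s$. Fix $\tau$ with $C\le\tau^{-1/2}$ and iterate. This gives $|\Omega(z,s)\cap\{d<t\}|\le C(t/s)^{1/2}s^n$, and hence
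\begin{equation}\label{layer}
\int_{\Omega(z,s)}d^{-1/4}\le Cs^{n-1/4}.
\end{equation}
Join $Y\in\Omega(x,r)$ to $X_*:=x+re(x,r)$ by the polygon through the points $\hat Y+se(\hat Y,s)$, where $s=2^{-k}r\ge d(Y)$ and $k\ge0$. By flatness, the side at scale $s$ has length at most $Cs$, and $d\sim s$ along it. The number of sides is at most $C(1+\log(r/d(Y)))\le C(r/d(Y))^{1/4}$.

Let $f_Y$ be the mean of $f$ over $B(Y,d(Y)/8)$. Poincar\'e's inequality on balls along the polygon gives
\[
|f_Y-f_{X_*}|^2\le C\Bigl(\frac r{d(Y)}\Bigr)^{1/4}\int_{\{Z\in\Omega(x,10r):\,|Z-Y|\le Cd(Z)\}}d^{2-n}|\nabla f|^2dZ .
\]
Integrate in $Y$ and use (\ref{layer}). Finally, $\int_{\Omega(x,r)}|f(Y)-f_Y|^2dY\le C\int_{\Omega(x,10r)} d^2|\nabla f|^2$ by a Whitney covering.
\end{proof}

\subsection{The oscillation of $\nabla^mu$}

For a null solution $u$, put $U:=\nabla^mu$ and let $\bar U_{x,r}$ be its mean over $\Omega(x,r)$. Define
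\[
D(x,r):=\Bigl(\fint_{\Omega(x,r)}|U-\bar U_{x,r}|^2\Bigr)^{1/2},\qquad E(x,r):=\frac{D(x,r)}{M(x,r)}.
\]
We measure the deviation of $\Omega$ from a half-space by
\begin{equation}\label{a1}
\alpha'(x,r):=\sup\Bigl\{r^{1-n}\Bigl|\int_\Omega\pa_\tau\varphi\Bigr|:\ \varphi\in\cT(x,r),\ |\tau|=1,\ \tau\perp e(x,r)\Bigr\}.
\end{equation}

\begin{lemma}\label{rank}
Let (\ref{flat}) hold with small $\delta$, and let $u$ be a null solution in $B(x,r)$. Then there is $a\in\R^l$ such that
\[
|\bar U_{x,r}-a\otimes e(x,r)^m|+|a|\,\alpha'(x,r)\le CD(x,r).
\]
\end{lemma}

\begin{proof}
Assume $x=0$, $r=1$ and $e(x,r)=e_n$. Let $V:=\nabla^{m-1}u$, and let $c_j$ be the mean of $\pa_jV$ over $\Omega(0,1)$. Since $V\in H^1$ vanishes outside $\Omega$, we have $\int_\Omega(\pa_jV\pa_n\varphi-\pa_nV\pa_j\varphi)=0$. Hence
\[
\Bigl|c_j\int_\Omega\pa_n\varphi-c_n\int_\Omega\pa_j\varphi\Bigr|\le CD(0,1)\|\nabla\varphi\|_\infty .
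\]
The choice $\varphi=\zeta$ gives $|c_j|\le CD$ for $j<n$. By symmetry of $\bar U_{0,1}$, all its components except $a:=\fint\pa_n^mu$ are then $O(D)$. A general $\varphi$ now gives the bound for $\alpha'$.
\end{proof}

The next lemma uses compactness as in the $L^p$ theory of flat domains; cf.\ \cite{BW}.

\begin{lemma}\label{decay}
There is $C_0\ge1$ such that for all $\theta\in(0,1/4)$ and $\eta>0$ one can find $\delta>0$ with the following property. If (\ref{flat}) holds and $u$ is a null solution in $B(x,r)$, then
\[
D(y,\theta r)\le C_0\theta D(x,r)+\eta M(x,r),\qquad y\in\Delta(x,r/2).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(A_j,\Omega_j,u_j,y_j)$ with $\delta_j\to0$, normalized so that $x=0$, $r=1$, $e=e_n$ and $M=1$. Each $u_j$ vanishes on $\{x_n<-\delta_j\}$, so the sequence is bounded in $H^m(B(0,1))$. Along a subsequence, $A_j\to A$, $y_j\to y$ and $u_j\rightharpoonup v$, where $v$ is a null solution for the half-space.

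Let $\xi\in C_0^\infty(B(0,1))$. Each term of $\cA_j(\xi u_j,\xi u_j)-\cA_j(u_j,\xi^2u_j)$ contains a derivative of $u_j$ of order less than $m$, so this difference passes to the limit. Since $\cA_j(u_j,\xi^2u_j)=\cA(v,\xi^2v)=0$, we obtain $\cA_j(\xi u_j,\xi u_j)\to\cA(\xi v,\xi v)$. By (\ref{LH}) and Plancherel's theorem, $\xi u_j\to\xi v$ in $H^m$. Therefore $D_v(y,\theta)\ge C_0\theta D_v(0,1)+\eta$.

On the other hand, Lemma~\ref{rank} and Friedrichs' inequality give $a$ with $\|v-ax_n^m/m!\|_{H^m(B_1^+)}\le CD_v(0,1)$. This difference lies in $\cV_0$. By Lemma~\ref{reg}, $D_v(y,\theta)\le C\theta D_v(0,1)$, which is a contradiction for $C_0\ge C$.
\end{proof}

We say that $({\rm H}_\eps)$ holds in $B(x_0,R)$ if $\Omega$ is $\eps$-flat there, $u$ is a null solution in $B(x_0,2R)$, and
\[
M(x,r)>0,\qquad E(x,r)\le\eps\qquad\text{for all }x\in\Delta(x_0,R),\ r\le R.
\]

\begin{proposition}\label{enter}
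For each $\eps>0$ there are $\delta,\theta,c\in(0,1)$ with the following property. Let $\Omega$ be $\delta$-flat in $B(x_0,R)$, let $u$ be a null solution there, and suppose that
\begin{equation}\label{slow}
M(x_0,\theta R)>\theta^{3/4}M(x_0,R).
\end{equation}
Then $({\rm H}_\eps)$ holds in $B(x_0,cR)$.
\end{proposition}

\begin{proof}
Let $\theta_1:=1/(8C_0)$ and let $\eps_1$ be small. Suppose that $E(x,r)\le\eps_1$ and $y\in\Delta(x,r/2)$. Then
\[
M(y,\theta_1r)\ge|\bar U_{x,r}|-CD(x,r)\ge M(x,r)/2,
\]
and Lemma~\ref{decay} with $\eta=\eps_1/4$ gives $E(y,\theta_1r)\le\eps_1$. By iteration, $E(y,s)\le C\eps_1$ for all $s\le\theta_1r$.

To start the iteration, apply Lemma~\ref{decay} with $\eta=\theta$. Together with (\ref{slow}) it gives $E(x_0,\theta R)\le(C_0+1)\theta^{1/4}$, which is at most $\eps_1$ for small $\theta$.
\end{proof}

\subsection{Pointwise estimates}

Whenever $({\rm H}_\eps)$ is assumed, $\eps$ is small, points lie in $B(x_0,cR)$, and radii are less than $cR$. The constant $c>0$ is so small that the hypotheses apply to every ball that occurs. It will be decreased finitely many times.

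If $B(x,r)\subset B(y,s)$ and $s\le100r$, then comparison with $|\bar U_{y,s}|$ gives
\begin{equation}\label{mono}
M(x,r)=(1+O(\eps))M(y,s),\qquad E(x,r)\le CE(y,s).
\end{equation}
For $X\in\Omega(x,r/2)$ with $d(X)\ge\theta r$ and $k\ge1$, interior estimates give
\begin{equation}\label{int}
|U(X)-\bar U_{x,r}|+r^k|\nabla^kU(X)|\le C_{k,\theta}D(x,r).
\end{equation}
Thus $|U(X)|\sim M(\hat X,3d(X))$, and
\begin{equation}\label{qdef}
q(X):=\frac{d(X)|\nabla U(X)|}{|U(X)|}\le CE(\hat X,3d(X))\le C\eps .
\end{equation}
Since $u$ vanishes on a fixed portion of $B(\hat X,3d(X))$, Poincar\'e's inequality and interior estimates also yield
\begin{equation}\label{low}
|\nabla^{m-k}u(X)|\le Cd(X)^k|U(X)|,\qquad0\le k\le m.
\end{equation}
Iteration of (\ref{mono}) shows that $|U|\le C(r/d)^{1/8}M(x,r)$ on $\Omega(x,10r)$. Lemma~\ref{poin} with $f=U$ therefore implies
\begin{equation}\label{Eq}
E(x,r)^2\le Cr^{-n}\int_{\Omega(x,10r)}q^2\,(r/d)^{1/2}dY .
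\end{equation}

Finally, let $d(y)<s/8$, $B(y,s/2)\subset B(x,r)$ and $r\le4s$. The vectors $N$, $s\pa_sN$ and $s\pa_{y_j}N$ all have the form $r^{1-n}\int_\Omega\nabla\varphi$ with $\varphi\in C\cT(x,r)$. By Lemma~\ref{rank}, their components orthogonal to $e(x,r)$ are $O(E(x,r))$. Hence
\begin{equation}\label{de}
|e(y,s)-e(x,r)|+s|\nabla_{y,s}e(y,s)|\le CE(x,r),\qquad s^2|\nabla_y^2e(y,s)|\le C.
\end{equation}

\section{Linearization of the Rellich identity}

\subsection{Statement of the main estimate}

Write $[\nabla^m,\varphi]w:=\nabla^m(\varphi w)-\varphi\nabla^mw$. For a null solution $u$, a test function $\varphi$ and a unit vector $e$, set
\[
I(\varphi,e):=\int_\Omega\bigl(2\langle AU,[\nabla^m,\varphi]\pa_eu\rangle-\langle AU,U\rangle\pa_e\varphi\bigr)dX .
\]
This is the inner variation of the energy, and it involves no derivative of $u$ of order above $m$. In a smooth domain it equals $\int\varphi W\,e\cdot\nu\,d\sigma$. The following quantity thus measures, in a weak sense, how far $W$ is from a constant:
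\begin{equation}\label{a2}
\alpha''(x,r):=\inf_{w\in\R}\ \sup_{\varphi\in\cT(x,r)}\frac{\bigl|I(\varphi,e)-w\int_\Omega\pa_e\varphi\bigr|}{r^{n-1}M(x,r)^2},\qquad e=e(x,r).
\end{equation}
Put $\alpha:=\min\{\alpha',\alpha''\}$ and $\Lambda:=10^m$.

\begin{proposition}\label{lin}
There is $C_1$ such that for every $\theta\in(0,1/(2\Lambda))$ one can find $\eps_\theta>0$ with the following property. Let $\Omega$ be $\eps_\theta$-flat in $B(x,r)$, let $u$ be a null solution there, and suppose that
\[
E(x,r)\le\eps_\theta,\qquad\alpha(x,r)\le\eps_\theta E(x,r).
\]
Then $q(X)\le C_1\theta E(x,r)$ for all $X\in\Omega$ with $|X-x|=d(X)=\theta r$.
\end{proposition}

\subsection{Proof of Proposition~\ref{lin}}

Consider a sequence of counterexamples with fixed $\theta$, in which the flatness constant, $E$ and $\alpha/E$ all tend to zero. We omit the index and pass to subsequences freely. Normalize so that $x=0$, $r=\Lambda$, $M(0,\Lambda)=1$ and $e(0,\Lambda)=e_n$, and write $E=E(0,\Lambda)>0$. We may assume that $A$ and the vector $a$ of Lemma~\ref{rank} converge. Note that $|a|\to1$ and $X\to\theta\Lambda e_n$.

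\smallskip
\noindent{\it Step I: The approximating polynomial.} By Lemma~\ref{rank} and $m$ applications of Lemma~\ref{poin},
\[
u=Q+Ev\quad\text{in }\Omega(0,1),\qquad\|v\|_{H^m(\Omega(0,1))}\le C,
\]
where $Q-ax_n^m/m!$ is a polynomial of degree less than $m$. Define $t\in\R$ and the functions $z$ and $g$ by
\[
z:=x_n-t=|a|^{-2}a\cdot\pa_n^{m-1}Q,\qquad g:=|a|^{-2}a\cdot\pa_n^{m-1}v .
\]
If $F\in W^{1,1}(B(0,1))$ vanishes a.e.\ outside $\Omega$, then
\begin{equation}\label{Z}
\int_\Omega\nabla(\psi F)=0,\qquad\psi\in C_0^\infty(B(0,1)).
\end{equation}
Apply this to $F=|a|^{-2}a\cdot\pa_n^{m-1}u$ and to $F(2z-F)$. On $\Omega$ these functions equal $z+Eg$ and $z^2-E^2g^2$. We obtain
\begin{equation}\label{mom}
\int_\Omega\nabla(\psi z)=-E\int_\Omega\nabla(\psi g),\qquad
\int_\Omega\nabla(\psi z^2)=E^2\int_\Omega\nabla(\psi g^2)=O(E^2).
\end{equation}
The first identity with $\psi=\zeta$ shows that $t\to0$.

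Let $P:=az^m/m!$. For $|\beta|<m$, the polynomial $\pa^\beta P$ is divisible by $z$. So (\ref{Z}) with $F=\pa^\beta u$, together with (\ref{mom}), gives
\[
\Bigl|\int_\Omega\pa_n\bigl(\zeta\,\pa^\beta(Q-P)\bigr)\Bigr|\le CE .
\]
On polynomials of degree less than $m$, these functionals converge to $p\mapsto-\int_\Pi\zeta\,\pa^\beta p$, and the limit functionals have no common nonzero null vector. Hence the coefficients of $Q-P$ are at most $CE$. We absorb this difference into $v$, which does not change $g$. From now on $u=P+Ev$.

\smallskip
\noindent{\it Step II: Dirichlet data of the limit.} Since $Lv=0$, the functions $v$ converge in $C^\infty_{\rm loc}(B_1^+)$ to a solution $v_\infty$ with $\|v_\infty\|_{H^m(B_1^+)}\le C$. Moreover, $1_\Omega\pa^\beta v\rightharpoonup1_{B_1^+}\pa^\beta v_\infty$ in $L^2(B(0,1))$ for $|\beta|\le m$. Let $g_\infty$ be the limit of $g$. By (\ref{mom}),
\begin{equation}\label{lim}
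\frac1E\int_\Omega\nabla(\psi z)\to e_n\int_\Pi\psi g_\infty,\qquad
\frac1E\int_\Omega\nabla(\psi z^k)\to0\quad(k\ge2).
\end{equation}
Take $F=\pa_n^ku$ in (\ref{Z}), divide by $E$ and pass to the limit. On $\Pi$ we find $\pa_n^kv_\infty=0$ for $k\le m-2$, and $\pa_n^{m-1}v_\infty=g_\infty a$. Thus $v_\infty\in\cV_a$, where $a$ now denotes the limit vector.

\smallskip
\noindent{\it Step III: The case $\alpha'=o(E)$.} For $k<n$ we have $\pa_k\varphi=\pa_n(z\pa_k\varphi)-\pa_k(z\pa_n\varphi)$. By (\ref{lim}) and (\ref{a1}),
\[
\int_\Pi g_\infty\pa_k\varphi=\lim\frac1E\int_\Omega\pa_k\varphi=0 .
\]
So $g_\infty$ equals a constant $b$ on $\Pi$, and $|b|\le C$ by the trace theorem. Lemma~\ref{reg}, applied to $v_\infty-b\,ax_n^{m-1}/(m-1)!\in\cV_0$, gives
\begin{equation}\label{bound}
|\nabla^{m+1}v_\infty|\le C\quad\text{in }B_{3/4}^+ .
\end{equation}

\smallskip
\noindent{\it Step IV: The case $\alpha''=o(E)$.} For smooth $u$, the expression $[\nabla^m,\varphi]\pa_nu-U\pa_n\varphi$ equals $\nabla^m(\varphi\pa_nu)-\pa_n(\varphi U)$. By approximation in $H^m$, its integral vanishes for our $u$ as well. Put $U^0:=\nabla^mP$ and $w^0:=\langle AU^0,U^0\rangle$. It follows that
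\begin{align*}
I(\varphi,e_n)&=2\int_\Omega\langle A(U-U^0),[\nabla^m,\varphi]\pa_nu\rangle
+\int_\Omega\bigl(w^0-\langle A(U-U^0),U-U^0\rangle\bigr)\pa_n\varphi\\
&=2E\int_\Omega\langle A\nabla^mv,\nabla^m(\varphi\pa_nP)\rangle+w^0\int_\Omega\pa_n\varphi+O(E^2).
\end{align*}
By (\ref{a2}) there are numbers $b$, independent of $\varphi\in C_0^\infty(B(0,1))$, such that
\[
\int_\Omega\langle A\nabla^mv,\nabla^m(\varphi\pa_nP)\rangle=b\int_\Omega\pa_n\varphi+o(1).
\]
The choice $\varphi=\zeta$ shows that $|b|\le C$. In the limit, with $P_\infty=ax_n^m/m!$, we have
\[
\cA(v_\infty,\varphi\pa_nP_\infty)=-b\int_\Pi\varphi,\qquad
\cA(P_\infty,\varphi\pa_nP_\infty)=-w^0\int_\Pi\varphi .
\]
The second identity is a direct integration, and $w^0\ge\kappa$ by (\ref{LH}). Hence $v_\infty-(b/w^0)P_\infty\in\cV_a$ satisfies the hypotheses of Lemma~\ref{reg}, and (\ref{bound}) holds again.

\smallskip
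In both cases $|U(X)|\to1$, and therefore
\[
q(X)/E\to\theta\Lambda|\nabla^{m+1}v_\infty(\theta\Lambda e_n)|\le C\Lambda\theta .
\]
The constant $C$ does not depend on $\theta$. For $C_1>C\Lambda$ this is a contradiction. \qed

\subsection{A Carleson measure estimate}

From here through Section~5 we assume $({\rm H}_\eps)$ and (\ref{AR}). For a function $b(y,s)$ put
\[
\cC[b](x,r):=r^{1-n}\int_0^r\!\!\int_{\Delta(x,r)}b(y,s)^2\,d\sigma(y)\frac{ds}s .
\]
Let $\alpha^*(y,s)$ be the supremum of $\alpha(z,\rho)$ over $z\in\Delta(y,s/2)$ and $s/4<\rho<s/2$.

\begin{proposition}\label{carl}
Let $0<\gamma<1$ and $\eps\le\eps(n,m,l,\kappa,\gamma)$. Then
\[
\cC[E](x,r)\le C\Bigl(\frac rR\Bigr)^{2\gamma}+C\int_r^{cR}\Bigl(\frac rt\Bigr)^{2\gamma}\cC[\alpha^*](x,t)\frac{dt}t .
\]
\end{proposition}

\begin{proof}
Let $\theta$ be small, $\eps\le\min\{\theta,\eps_\theta\}$, and $\rho=\rho(X):=d(X)/\theta$. Then
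\[
q(X)\le C_1\theta E(\hat X,\rho)+C_\theta\alpha(\hat X,\rho).
\]
Indeed, if $\alpha\le\eps_\theta E$ this is Proposition~\ref{lin}. Otherwise it follows from $q(X)\le C_\theta E(\hat X,\rho)$, a consequence of (\ref{mono}) and (\ref{qdef}). By (\ref{Eq}),
\begin{equation}\label{point}
\begin{split}
q(X)^2\le{}& C_2\theta^2\rho^{-n}\int_{\Omega\cap B(X,11\rho)}q(Y)^2\Bigl(\frac\rho{d(Y)}\Bigr)^{1/2}dY\\
&+C_\theta\rho^{1-n}\int_{2\rho}^{4\rho}\!\!\int_{\pa\Omega\cap B(X,2\rho)}(\alpha^*)^2\,d\sigma\frac{ds}s ,
\end{split}
\end{equation}
where $C_2$ is independent of $K$ and $\theta$.

Let $\omega(X):=(1+|X-x|/r)^{1-n-2\gamma}$. For $Y\in\Omega$ and $t\ge d(Y)/24$, let $S$ be the set of $X\in\Omega\cap B(Y,22t)$ with $t\le\rho(X)<2t$. We claim that
\begin{equation}\label{schur}
\int_S\omega(X)\frac{dX}{d(X)}\le C(n,\gamma)\,\theta^{-2\gamma}t^{n-1}\omega(Y).
\end{equation}
Since $\eps\le\theta$, the set $S$ lies in a slab of width $C\theta t$. If $r+|Y-x|\ge44t$, then $\omega\sim\omega(Y)$ on $S$, and the claim follows. In the remaining case $\omega(Y)\ge c(r/t)^{n-1+2\gamma}$. Since $|X-x|\ge\theta t$ on $S$, integration over the slab bounds the left side by $Cr^{n-1+2\gamma}(\theta t)^{-2\gamma}$. This proves (\ref{schur}).

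Let $R_1$ be a small multiple of $R$, depending on $\theta$. Let $0\le\eta\le1$ be a $C/R_1$-Lipschitz function supported in $B(x,R_1)$ and equal to $1$ on $B(x,R_1/2)$. For $\tau>0$ put $\chi:=\min\{1,d/\tau\}^{1/4}$ and
\[
J:=\int_\Omega\eta\,\omega\,\chi\,q^2\,\frac{dX}d .
\]
This is finite by (\ref{AR}) and (\ref{qdef}). For the pairs $X,Y$ in (\ref{point}),
\[
\chi(X)\le C(\rho/d(Y))^{1/4}\chi(Y),\qquad
\eta(X)\le\eta(Y)+C_\theta\frac{d(X)}R\,1_{\{|X-x|\ge c_\theta R\}} .
\]
Insert (\ref{point}) into $J$ and treat the resulting three terms in turn.

For the term containing $\eta(Y)$, integrate first in $X$, use (\ref{schur}), and sum $t^{-1}(t/d(Y))^{3/4}$ over dyadic $t\ge d(Y)/24$. The result is at most $C_3\theta^{2-2\gamma}J$, with $C_3$ independent of $K$ and $\theta$.

In the term containing $d(X)/R$, the average in $Y$ is bounded and $\omega\le C_\theta(r/R)^{n-1+2\gamma}$. This term contributes at most $C_\theta r^{n-1}(r/R)^{2\gamma}$.

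By Fubini's theorem, the term containing $\alpha^*$ is at most
\[
C_\theta\iint_{|y-x|+s\le CR_1/\theta}\Bigl(1+\frac{|y-x|+s}r\Bigr)^{1-n-2\gamma}(\alpha^*)^2d\sigma\frac{ds}s
\le C_\theta r^{n-1}\!\int_r^{cR}\!\Bigl(\frac rt\Bigr)^{2\gamma}\cC[\alpha^*](x,t)\frac{dt}t .
\]
Now fix $\theta$ with $C_3\theta^{2-2\gamma}\le1/2$, absorb the first term, and let $\tau\to0$. It remains to note that (\ref{Eq}) and (\ref{AR}) give
\[
\cC[E](x,r)\le Cr^{1-n}\int_{\Omega(x,11r)}q^2\,\frac{dX}d . \qedhere
\]
\end{proof}

\section{Boundary values of $\nabla^mu$}

\subsection{A square function}

For $F\in L^2(\sigma)$ put
\[
F_{y,s}:=\frac{\int\zeta_{y,s}F\,d\sigma}{\int\zeta_{y,s}\,d\sigma},\qquad
\beta_F(y,s):=\sup\Bigl\{s^{1-n}\Bigl|\int\varphi F\,d\sigma\Bigr|:\varphi\in\cT(y,s),\ \int\varphi\,d\sigma=0\Bigr\}.
\]
Subtracting a multiple of $\zeta_{y,s}$ from $\varphi$, we see that
\begin{equation}\label{beta}
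\Bigl|\int\varphi\,(F-F_{y,s})\,d\sigma\Bigr|\le Cs^{n-1}\beta_F(y,s),\qquad\varphi\in\cT(y,s).
\end{equation}
The function $\beta_F$ has the same monotonicity as $E$ in (\ref{mono}). The next lemma is the $L^2$ bound for M.\,Wilson's intrinsic square function \cite{Wi}, transferred to $\pa\Omega$.

\begin{lemma}\label{sq}
We have $\cC[\beta_F](x,r)\le C\inf_c\fint_{\Delta(x,3r)}|F-c|^2d\sigma$.
\end{lemma}

\begin{proof}
For each $s=2^{-k}r$, $k\ge0$, take a maximal $s$-separated subset of $\Delta(x,r)$. At each of its points $y$ choose a function $\varphi$ nearly extremal for $\beta_F(y,2s)$, and put $\psi:=s^{(1-n)/2}\varphi$. By monotonicity, it suffices to prove Bessel's inequality for this family in $L^2(\sigma)$. If $\psi,\psi'$ have scales $s\ge s'$, the cancellation of $\psi'$ gives $|\int\psi\psi'd\sigma|\le C(s'/s)^{(n+1)/2}$. The integral vanishes unless the supports meet. Schur's test with weights $s^{(n-1)/2}$ shows that the Gram matrix is bounded.
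\end{proof}

By the Gauss--Green formula and (\ref{edef}),
\begin{equation}\label{nubar}
\nu_{y,s}=-|\nu_{y,s}|\,e(y,s),\qquad c\le|\nu_{y,s}|\le1 .
\end{equation}
Thus (\ref{beta}) gives $\alpha'\le C\beta_\nu$. By Lemma~\ref{sq} and the John--Nirenberg inequality,
\begin{equation}\label{geo}
\cC[\alpha^*](x,t)\le C\,\cC[\beta_\nu](x,t)\le C\min\{1,[\nu]_{x,Ct}^2\}.
\end{equation}
Proposition~\ref{carl} now shows that $\cC[E]\le C$.

\subsection{Nontangential limits}

We approach the boundary along the curves $s\mapsto y+se(y,s)$. Mollified parametrizations whose derivatives are controlled by mean oscillations, as in (\ref{de}), were used for higher order systems in \cite{MMS}. As in the area integral estimates of \cite{DKPV}, the system serves to exchange normal derivatives for tangential ones.

\begin{proposition}\label{fatou}
At a.e.\ $x$, we have $E(x,r)\to0$ as $r\to0$, and $U$ has a nonzero nontangential limit $\pa_\nu^mu\otimes\nu^m$. Moreover, for all $x$ and $r$,
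\begin{gather}
\fint_{\Delta(x,r)}\Bigl(|\nu+e(x,r)|+\bigl|\log W-\log\langle A\bar U_{x,r},\bar U_{x,r}\rangle\bigr|\Bigr)d\sigma\le C\,\cC[E](x,16r)^{1/2},\label{osc}\\
\Bigl|\log M(x,r)^2-\fint_{\Delta(x,r)}\log W\,d\sigma\Bigr|\le C.\label{smir}
\end{gather}
\end{proposition}

\begin{proof}
{\it Step I: An approximate conservation law.} For $d(y)<s/8$ let $e=e(y,s)$ and $X=y+se$, and define
\[
T(y,s):=\sum_{k=0}^{2m-1}\frac{(-s)^k}{k!}(\pa_e^kU)(X).
\]
This is the Taylor polynomial of $U$ centered at $X$, evaluated at $y$. In this step $E$, $M$ and $\bar U$ are evaluated at $(z,3s)$, where $z\in\pa\Omega$ is any point with $|y-z|<s/8$. Since $d(X)\ge s/2$, the estimates (\ref{int}), (\ref{de}) and Lemma~\ref{rank} give
\begin{equation}\label{Tb}
|T-\bar U|+|T-a\otimes e^m|+s|\nabla_yT|+s^2|\nabla_y^2T|\le CEM
\end{equation}
for some $a\in\R^l$. Also $\pa_sX=e+O(E)$ and $\nabla_yX={\rm Id}+O(E)$. Differentiating a Taylor polynomial with respect to its center leaves only the top order term. Hence
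\begin{equation}\label{dT}
\pa_sT=\frac{(-s)^{2m-1}}{(2m-1)!}(\pa_e^{2m}U)(X)+O(E^2M/s).
\end{equation}
Let $L(\xi)$ be the symbol of $L$. The matrix $L(e)$ is invertible, and $L(\xi)-(\xi\cdot e)^{2m}L(e)$ vanishes on the line $\R e$. So the equation $LU=0$ can be written as
\begin{equation}\label{tang}
\pa_e^{2m}U=\sum_{j=1}^nB_j(e)\,\pa_j\nabla^{2m-1}U,\qquad\sum_{j=1}^n(e\cdot e_j)B_j(e)=0,
\end{equation}
with linear maps $B_j(e)$ depending smoothly on the unit vector $e$.

Regard $T$ as a linear map on $\R^n$, by contraction in one index, and put
\[
f(y,s):=\Phi(T,e):=\Bigl(\log\langle AT,T\rangle,\ \frac T{|T|},\ \frac{T^*Te}{|T|^2}\Bigr).
\]
By (\ref{LH}) and (\ref{Tb}), $\Phi$ is smooth at these arguments, and its derivatives of order $k\ge1$ in $T$ are $O(M^{-k})$. Furthermore $T^*T/|T|^2=e\otimes e+O(E)$, and $e\cdot\pa_se=0$. Thus the last entry of $f$ is $e+O(E)$, and $\pa_sf=\Phi_T\,\pa_sT+O(E^2/s)$. Set
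\[
\Psi_j(y,s):=\frac{(-s)^{2m-1}}{(2m-1)!}\,\Phi_T(T,e)B_j(e)(\nabla^{2m-1}U)(X).
\]
For each scalar component of $f$ this defines a vector field $\Psi$. From (\ref{int}), (\ref{de}) and (\ref{Tb})--(\ref{tang}) we obtain
\begin{equation}\label{cons}
\pa_sf=\dv_y\Psi+O(E^2/s),\qquad\Psi\cdot e=0,\qquad|\Psi|+s|\nabla_y\Psi|+s^2|\nabla_y^2\Psi|\le CE .
\end{equation}

\smallskip
\noindent{\it Step II: Convergence in $L^1$.} Let $|h|\le1$ be supported in $\Delta(x,r)$, and let $s\le r$. Take a partition of unity $\{\chi_i\}$ near $\Delta(x,r)$, with $\chi_i\in C_0^\infty(B(y_i,s/8))$, $y_i\in\Delta(x,r)$, $|\nabla^k\chi_i|\le C_ks^{-k}$, and bounded overlap of the balls. Put $Z_i:=\chi_i\Psi$, $E_i:=E(y_i,3s)$ and $e^i:=e(y_i,s)$. The first derivatives of $Z_i$ belong to $(CE_i/s)\cT(y_i,s)$.

By the Gauss--Green formula,
\[
\int\bigl((\nu\cdot e^i)\dv Z_i-\nu\cdot\pa_{e^i}Z_i\bigr)\,d\sigma=0 .
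\]
Replace $\nu$ by $\nu_{y_i,s}$, using (\ref{beta}) and (\ref{nubar}). The function $e^i\cdot Z_i=\chi_i(e^i-e)\cdot\Psi$ has gradient $O(E_i^2/s)$. Therefore
\[
\Bigl|\int\dv Z_i\,d\sigma\Bigr|\le Cs^{n-2}E_i\bigl(E_i+\beta_\nu(y_i,s)\bigr).
\]
By (\ref{beta}) again, $|\int h\dv Z_i\,d\sigma|$ obeys the same bound with $\beta_\nu+\beta_h$ in place of $\beta_\nu$. Summing over $i$ and using (\ref{cons}), we get
\[
\Bigl|\int h\,\pa_sf\,d\sigma\Bigr|\le\frac Cs\int_{\Delta(x,2r)}\bigl[E\,(E+\beta_\nu+\beta_h)\bigr](y,4s)\,d\sigma(y).
\]
The quantities $\cC[E]$, $\cC[\beta_\nu]$ and $\cC[\beta_h]$ are bounded. Integrate in $s$, apply the Cauchy--Schwarz inequality, and take the supremum over $h$. For $r_1<r_2\le r$ this gives
\[
\fint_{\Delta(x,r)}|f(y,r_1)-f(y,r_2)|\,d\sigma\le C\Bigl(r^{1-n}\int_0^{4r_2}\!\!\int_{\Delta(x,2r)}E^2\,d\sigma\frac{ds}s\Bigr)^{1/2}.
\]
So $f(\cdot,s)$ has a limit $f_0$ in $L^1(\sigma)$ as $s\to0$. By (\ref{de}) and (\ref{Tb}), $|f(y,r)-f(x,r)|\le CE(x,4r)$ on $\Delta(x,r)$. By (\ref{mono}), $E(x,4r)^2\le C\,\cC[E](x,16r)$. Hence
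\begin{equation}\label{f0}
\fint_{\Delta(x,r)}|f_0-f(x,r)|\,d\sigma\le C\,\cC[E](x,16r)^{1/2}.
\end{equation}

\smallskip
\noindent{\it Step III: Pointwise limits.} Apply Lebesgue's differentiation theorem to the functions $y\mapsto\int_0^tE(y,s)^2ds/s$, and then let $t\to0$ along a sequence. This shows that $\cC[E](x,r)\to0$, and hence $E(x,r)\to0$, for a.e.\ $x$. Let such an $x$ also be a Lebesgue point of $f_0$ and $\nu$. Then $f(x,r)\to f_0(x)$ by (\ref{f0}), and $e(x,r)\to-\nu(x)$ by (\ref{nubar}).

The first two entries of $f$ determine $T$, so $T(x,r)$ has a nonzero limit. By (\ref{Tb}) and (\ref{int}), this limit has the stated form and is the limit of $U$ in every cone $\{X\in\Omega:|X-x|\le C'd(X)\}$. Thus the first and last entries of $f_0$ are $\log W$ and $-\nu$. Now (\ref{osc}) follows from (\ref{f0}) and (\ref{Tb}). It implies (\ref{smir}), because $\langle A\bar U_{x,r},\bar U_{x,r}\rangle\sim M(x,r)^2$.
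\end{proof}

\subsection{The Rellich identity}

\begin{lemma}\label{rell}
There is $c_0>0$ such that if $[\log W]_{x,Cr}\le c_0$, then
\[
I(\varphi,e)=\int\varphi W\,e\cdot\nu\,d\sigma\qquad\text{for }\varphi\in C_0^\infty(B(x,r)),\ |e|=1 .
\]
\end{lemma}

\begin{proof}
By the John--Nirenberg inequality, $W\in L^2(\Delta(x,3r))$. By (\ref{smir}) and Jensen's inequality, the truncated nontangential maximal function of $|U|^2$ is dominated by the Hardy--Littlewood maximal function of $W$. It is therefore integrable on $\Delta(x,2r)$.

Let $\chi_t$ be smooth, equal to $0$ outside $\Omega\cap\{d>t\}$ and to $1$ on $\Omega\cap\{d\ge2t\}$, with $|\nabla^k\chi_t|\le C_kt^{-k}$. Let $G$ be a vector field on $\Omega$, vanishing off ${\rm supp}\,\varphi$, with nontangential limits a.e.\ and an integrable truncated maximal function. By Fubini's theorem and dominated convergence,
\[
\limsup_{t\to0}\frac1t\int_{\Omega\cap\{t\le d\le2t\}}|G|\,dX\le C\int|G|\,d\sigma .
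\]
Consequently $-\int G\cdot\nabla\chi_t\to\int G\cdot\nu\,d\sigma$. Indeed, for smooth fields this is the Gauss--Green formula, and smooth fields are dense in $L^1(\sigma)$.

Since $Lu=0$ in $\Omega$, we have $I(\varphi\chi_t,e)=0$, so $I(\varphi,e)=I(\varphi(1-\chi_t),e)$. By (\ref{low}), the terms of the last integrand in which a derivative falls on $\varphi$ are $O(|U|^2)$. They are supported in $\{d\le2t\}$, so their integrals tend to zero. In the other terms we use
\[
[\nabla^m,\chi_t]\pa_eu=\sum_{k=0}^{m-1}\nabla^k\bigl(\nabla\chi_t\otimes\nabla^{m-1-k}\pa_eu\bigr).
\]
For $k\ge1$, move $\nabla^k$ onto $\varphi AU$. By (\ref{int}) and (\ref{low}), the new integrand is
\[
O\bigl(t^{-1}(E(\hat X,3d)+t)|U|^2\bigr)\quad\text{on }\{t\le d\le2t\}.
\]
Its integral tends to zero, because $E(y,s)\to0$ for a.e.\ $y$. What remains is $-\int G\cdot\nabla\chi_t$, where
\[
G\cdot\xi:=\varphi\bigl(2\langle AU,\xi\otimes\nabla^{m-1}\pa_eu\rangle-\langle AU,U\rangle\,e\cdot\xi\bigr).
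\]
On the boundary $U=\pa_\nu^mu\otimes\nu^m$, and so $G\cdot\nu=\varphi W\,e\cdot\nu$.
\end{proof}

\begin{lemma}\label{dyn}
We have $\cC[\alpha^*](x,t)\le C\,[\log W]_{x,Ct}^2$.
\end{lemma}

\begin{proof}
By (\ref{geo}), we may assume that the right side is small, so that Lemma~\ref{rell} applies in $B(x,3t)$. Multiply $u$ by a constant so that $\log W$ has mean zero on $\Delta(x,3t)$. Put $F:=(W-1)\nu$ and $H:=|W-1|+|\log W|$. The John--Nirenberg inequality gives
\[
\fint_{\Delta(x,3t)}H^2d\sigma\le C[\log W]_{x,Ct}^2 .
\]

Let $B(y,s)\subset B(x,2t)$ and $e=e(y,s)$. Choose $b\in\R$ so that $(F-b\nu)_{y,s}\cdot e=0$. By (\ref{nubar}), $|b|\le C\fint_{\Delta(y,s)}H\,d\sigma$. For $\varphi\in\cT(y,s)$, Lemma~\ref{rell} and (\ref{beta}) give
\[
\Bigl|I(\varphi,e)-(1+b)\int_\Omega\pa_e\varphi\Bigr|=\Bigl|\int\varphi\,(F-b\nu)\cdot e\,d\sigma\Bigr|\le Cs^{n-1}(\beta_F+|b|\beta_\nu)(y,s).
\]
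If $\fint_{\Delta(y,s)}H\,d\sigma\le1$, then $M(y,s)\sim1$ by (\ref{smir}), and this estimate bounds $\alpha''$. Otherwise we use $\alpha'\le C\beta_\nu$. In either case
\[
\alpha(y,s)\le C\beta_F(y,s)+C\beta_\nu(y,s)\fint_{\Delta(y,s)}H\,d\sigma .
\]
By monotonicity of the right side, the same holds for $\alpha^*$. Apply Lemma~\ref{sq} to the first term. For the second, apply Carleson's embedding theorem to $\beta_\nu^2\,d\sigma\,ds/s$, which is a Carleson measure by (\ref{geo}). Each term contributes at most $C\fint_{\Delta(x,3t)}H^2d\sigma$ to $\cC[\alpha^*](x,t)$.
\end{proof}

\section{Conclusion of the proofs and comments}

\subsection{Proofs of Theorems~\ref{main} and \ref{global}}

Both theorems follow from the next estimate.

\begin{theorem}\label{quant}
For each $\gamma\in(0,1)$ there is $\eps=\eps(n,m,l,\kappa,\gamma)>0$ with the following property. Assume $({\rm H}_\eps)$ and (\ref{AR}) in $B(x_0,R)$. Then $W$ is defined a.e.\ on $\Delta(x_0,2cR)$, and for $x\in\Delta(x_0,cR)$ and $r\le cR$,
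\begin{equation}\label{final}
[\nu]_{x,r}^2+[\log W]_{x,r}^2\le C\Bigl(\frac rR\Bigr)^{2\gamma}
+C\int_r^{cR}\Bigl(\frac rt\Bigr)^{2\gamma}\min\bigl\{[\nu]_{x,t},[\log W]_{x,t}\bigr\}^2\frac{dt}t .
\end{equation}
The constants $c$ and $C$ depend only on $n,m,l,\kappa,\gamma,K$.
\end{theorem}

\begin{proof}
Denote the minimum in (\ref{final}) by $\mu(x,t)$. It is at most $2$ and is monotone under inclusion of balls. By (\ref{geo}) and Lemma~\ref{dyn}, $\cC[\alpha^*](y,t)\le C\mu(y,Ct)^2$.

Let $B(y,s)\subset B(x,r)$. By (\ref{osc}) and Proposition~\ref{carl}, the squared mean oscillations of $\nu$ and $\log W$ on $\Delta(y,s)$ are at most
\[
C\Bigl(\frac sR\Bigr)^{2\gamma}+C\int_s^{cR}\Bigl(\frac st\Bigr)^{2\gamma}\mu\bigl(x,C\max\{r,t\}\bigr)^2\frac{dt}t .
\]
Split the integral at $t=r$ and rescale $t$. Since $\mu$ is bounded, values of $t$ comparable to $R$ contribute only $C(r/R)^{2\gamma}$. This gives (\ref{final}).
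\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\gamma=1/2$, then $\eps$ from Theorem~\ref{quant}, and then $\delta$ from Proposition~\ref{enter}. Inequality (\ref{slow}) holds for arbitrarily small radii, since otherwise $M(x_0,r)=O(r^{3/4})$, contrary to nondegeneracy. So $({\rm H}_\eps)$ holds in a ball centered at $x_0$. Proposition~\ref{fatou} gives the boundary values, and (\ref{final}) shows that $\log W\in{\rm BMO}$. Letting $r\to0$ in (\ref{final}) proves (\ref{equiv}).

Suppose now that one of $\nu$ and $\log W$ is in $C^\lambda$ near $x_0$. By (\ref{final}) and Campanato's criterion, both have H\"older continuous representatives. Hence $\pa\Omega$ is a $C^1$ hypersurface near $x_0$; see \cite[Theorem~4.11]{Gi}. It is then as flat as we please in small balls, and we may repeat the argument with $\gamma>\lambda$. The right side of (\ref{final}) is now $O(r^{2\lambda})$, so both functions are in $C^\lambda$.
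\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Inequality (\ref{slow}) holds for arbitrarily large $R$, since otherwise $M(x_0,R)\ge cR^{3/4}$ along a sequence $R\to\infty$. So $({\rm H}_\eps)$ holds in arbitrarily large balls, and we may let $R\to\infty$ in (\ref{final}). If $W$ is constant, then $\nu$ is constant, and $\Omega$ is a half-space.
\end{proof}

\subsection{Comments on the hypotheses}

We first show that nondegenerate null solutions exist, after decreasing $\delta$ if necessary. Let $\Omega$ be $\delta$-flat in $B(0,1)$, with $e=e_n$ for this ball. Put $P:=a(x_n-2\delta)_+^m/m!$, where $|a|=1$. By the Lax--Milgram lemma there is $w\in H_0^m(\Omega(0,1))$ such that $u=P+w$ is a null solution. Since $\int\nabla^mw=0$,
\[
\kappa\|\nabla^mw\|_2^2\le-\cA(P,w)=\int_{|x_n|<2\delta}\langle A(a\otimes e_n^m),\nabla^mw\rangle\le C\sqrt\delta\,\|\nabla^mw\|_2 .
\]
Thus $M(0,\theta)$ and $M(0,1)$ are both close to $1$, and (\ref{slow}) holds. By Proposition~\ref{enter} and (\ref{mono}), $M(0,r)\ge cr^{C\eps}$, so $u$ is nondegenerate at $0$.

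Nondegeneracy cannot be omitted. The function $x_1x_n^m$ is a polyharmonic null solution in the half-space, and $\log W=2\log|x_1|+{\rm const}$ is not in VMO.

Flatness cannot be omitted, even for Lipschitz domains in the plane. Let $\vartheta_0\in(\pi,2\pi)$ solve $\tan\vartheta_0=\vartheta_0$. In the sector $0<\vartheta<\vartheta_0$ consider
\[
u=r^2\bigl(1-\cos2\vartheta-\vartheta_0^{-1}(2\vartheta-\sin2\vartheta)\bigr),
\]
a homogeneous solution that appears in \cite{LN}. It is clamped on both sides, and $\Delta u=4-8\vartheta/\vartheta_0$ is harmonic. So $u$ is a nondegenerate null solution for $\Delta^2$ with $W\equiv16$, while $\nu$ jumps at the vertex.

Condition (\ref{AR}) cannot be weakened to finiteness of $\sigma$, even for the Laplacian. The non-Smirnov domains of P.\,Duren, H.\,Shapiro and A.\,Shields \cite{DSS} can be taken arbitrarily flat. They have rectifiable boundary and constant Poisson kernel, but they are not of class $C^1$.

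Finally, the symmetry of $A$ is used in an essential way in the Rellich identity. We make no claim about nonsymmetric systems.

\end{document}
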